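# The divergence spectrum of CAT(0) square complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct CAT(0) groups whose divergence is neither polynomial of integer degree nor exponential. This answers a question of Behrstock and Druţu. The groups are fundamental groups of compact nonpositively curved square complexes. We obtain divergence $r^\alpha$ for every real $\alpha\ge2$ that can be computed to within $1/m$ in time $2^{O(m)}$, for example $r^{5/2}$, $r^{\sqrt5}$ and $r^\pi$. Conversely, if a CAT(0) group has divergence $r^\alpha$, then $\alpha$ can be computed to within $1/m$ in space $2^{O(m)}$. We also realize $r^2\log r$, $r^3/\log r$ and oscillating functions, and we show that cubic divergence is undecidable.

## 1. Introduction

Let $G$ be a finitely generated group with word length $|\cdot|$, and let $0<\rho\le1$. For $x,y\in G$ with $|x|=|y|=r$, consider the length of a shortest edge path from $x$ to $y$ all of whose vertices $g$ satisfy $|g|\ge\rho r$. Let $\mathrm{Div}_\rho(r)$ be the supremum of these lengths.

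We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants for large $r$. We say that $G$ *has divergence* $f$ if $\mathrm{Div}_\rho\asymp f$ for all sufficiently small $\rho$. For the functions $f$ in this paper, this agrees with Gersten's quasi-isometry invariant [Ge].

### Previous results

Gromov expected divergence in nonpositive curvature to be linear or exponential [Gr]. Gersten found a CAT(0) group with quadratic divergence [Ge]. Macura [Ma], and independently Behrstock and Druţu [BD], found CAT(0) groups with divergence $r^n$ for every positive integer $n$.

Behrstock and Druţu then asked whether the divergence of a CAT(0) group can lie strictly between $r^n$ and $r^{n+1}$, and which functions occur [BD, Questions 1.3 and 1.4]. Brady and Tran restate the problem as follows: can the divergence of a CAT(0) group be anything other than polynomial or exponential [BT2, Question 1.1]? The best previous results I know are these.

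- No other behaviour occurs for one-ended right-angled Artin groups [BC] or right-angled Coxeter groups [Le].
- A CAT(0) group with superlinear divergence has at least quadratic divergence. This combines [DMS], [KR] or [PSZ], and [KL, Proposition 3.3].
- Tran found individual non-periodic geodesics with divergence $r^\alpha$ in CAT(0) groups [Tr].
- Brady and Tran found finitely presented groups with divergence $r^n\log r$, and with divergence $r^\alpha$ for a dense set of $\alpha\ge2$ [BT1]. They later found such groups among subgroups of CAT(0) groups [BT2]. These examples are not themselves CAT(0).

### New results

Call the fundamental group of a compact nonpositively curved square complex a *square group*. Macura's examples are square groups.

Let $\mathcal T$ be the set of real numbers $\alpha$ for which some algorithm, given $m$, outputs a rational within $1/m$ of $\alpha$ in time $2^{O(m)}$. Define $\mathcal S$ in the same way with space in place of time. The set $\mathcal T$ contains all real algebraic numbers, $e$ and $\pi$.

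**Theorem A.**
1. *For every $\alpha\in\mathcal T$ with $\alpha\ge2$, some square group has divergence $r^\alpha$.*
2. *If a CAT(0) group has divergence $r^\alpha$ with $\alpha>1$, then $\alpha\ge2$ and $\alpha\in\mathcal S$. If $\mathsf P=\mathsf{NP}$, then $\alpha\in\mathcal T$.*

So a CAT(0) group with any exponent $\alpha>1$ not covered by part 1 would prove $\mathsf P\ne\mathsf{NP}$. The theorem is an analogue of the description of Dehn function exponents by Sapir, Birget and Rips [SBR].

Call a positive function $h$ *admissible* if it satisfies two conditions:

- For some $\varepsilon>0$ and large $r$, the function $h(r)/r^\varepsilon$ is nondecreasing and $h(r)/r^{1-\varepsilon}$ is nonincreasing.
- For each $\tau>0$, some algorithm computes an integer $\log_2h(2^m)+O(1)$ from $m$ in time $O(2^{\tau m})$.

**Theorem B.**
1. *Let $n\ge2$ be an integer and let $h$ be admissible. Each of $r^nh(r)$, $\ r^n\log r$ and $r^{n+1}/\log r$ is the divergence of a square group.*
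2. *There are two square groups whose divergence functions are incomparable.*
3. *No algorithm decides, given a compact nonpositively curved square complex, whether its fundamental group has cubic divergence.*

All the examples come from one construction. A *tripling machine* is a deterministic one-tape Turing machine with a fixed initial configuration. Its tape is finite, of length a power of $3$, and its alphabet $A$ contains a symbol $\#$. Each instruction takes a state $q$ to a state $q'\neq q$ and is of one of three kinds.

- **Write $a\to a'$.** This applies when the head scans $a$.
- **Move** left or right. This applies unless the head would leave the tape.
- **Triple.** This applies when the head is on the last cell and that cell is the only one containing $\#$. It replaces each symbol by three copies of itself and puts the head on the new last cell.

Deterministic means that at most one instruction applies to each configuration. The condition $q'\ne q$ can always be arranged by adding a parity bit to the state.

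Let $\ell(n)$ be the tape length after $n$ steps; it stays constant if the machine halts. Put
$$\kappa(r)=\min\{n\ge1: n\,\ell(n)\ge r\}.$$
Then $\kappa$ is nondecreasing and unbounded, and $\kappa(ar)\le a\kappa(r)$ for integers $a\ge1$.

**Theorem C.** *From a tripling machine and an integer $d\ge1$, one can effectively construct a compact nonpositively curved square complex whose fundamental group satisfies, for every $\rho\in(0,1]$,*
$$\mathrm{Div}_\rho(r)\asymp r^{d+1}\kappa(r).$$

I do not settle whether a CAT(0) group can have superpolynomial but subexponential divergence.

### The idea

We turn the run of the machine into a chain of periodic flats. A detour at radius $r$ can follow $n$ links of this chain at cost about $nr$. It then reaches a ray with one obstacle in every $\ell(n)$ letters, and passing each obstacle costs about $r$. The best total cost is about
$$r\cdot\min_n\bigl(n+r/\ell(n)\bigr)\asymp r\kappa(r).$$
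The main work is to build the chain so that it has no shortcuts (Section 4), and to show that every detour must follow it (Section 7). A tower of HNN extensions supplies the factor $r^d$.

Several ingredients have precedents. The link between deterministic tiles and square complexes is due to Kari and Papasoglu [KP] and Wise [Wi]. Lukkarila simulated Turing machines by such tiles [Lu]. Rectangles of prime-power size appear in arithmetic square complexes [Bo]. Checking a map together with its inverse is in the spirit of Bennett [Be]. The tower is a variant of those in [Ma, BD], and the last step of the upper bound is the comb argument of [BT1].

## 2. Tiles and square complexes

A *tile set* has two disjoint finite alphabets, of *horizontal* and *vertical* letters. A tile is a unit square with horizontal letters on its bottom and top, and vertical letters on its left and right. The tile set is *deterministic* if, for each of the four corners, a tile is determined by the two letters meeting at that corner.

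The associated complex $X$ has one vertex, an oriented loop for each letter, and a square for each tile. The square imposes the relation $\text{bottom}\cdot\text{right}=\text{left}\cdot\text{top}$. The vertex link is bipartite, and determinism says that it has no double edges. So $X$ is nonpositively curved. Its universal cover $\widetilde X$ is CAT(0), and the 1-skeleton of $\widetilde X$ is the Cayley graph of $G=\pi_1X$. All distances are measured in this graph. A path is *reduced* if it has no backtracking.

We use the following standard facts [Sa, HW].

- Each hyperplane separates $\widetilde X$, and a geodesic crosses it at most once. No three hyperplanes cross pairwise. Two hyperplanes dual to horizontal edges never cross, and the same holds for vertical edges.
- The carrier of a hyperplane is the product of a tree and an interval. Its two boundary trees, the *sides* of the hyperplane, are convex. A reduced path with only horizontal edges, or only vertical edges, is convex and geodesic.
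- If $\mathcal B$ is a convex subcomplex, so is the union of the closed cells meeting $\mathcal B$.
- Each vertex $x$ has a *gate* $\pi(x)\in\mathcal B$, which lies on a geodesic from $x$ to any given vertex of $\mathcal B$. The hyperplanes separating $x$ from $\pi(x)$ are those separating $x$ from $\mathcal B$. If the hyperplane dual to an edge meets $\mathcal B$, then $\pi$ sends that edge to an edge dual to the same hyperplane. Otherwise $\pi$ collapses the edge.

The vertices of the *row graph* are the nonempty positive words in the horizontal letters. Each row of matching tiles is a directed edge from its bottom word to its top word, labelled by its leftmost vertical letter. In the *column graph*, each column is an edge from its left word to its right word, labelled by its lowest horizontal letter.

Write $\mathcal C(w)$ for the component of a word $w$ in the appropriate graph. A path in $\mathcal C(w)$ *reads* the product of its labels, with a label inverted when its edge is traversed backwards.

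A *rectangle* in $\widetilde X$ is a combinatorial map from a rectangular grid for which every grid line is a reduced path. The definitions give:

> **(R)** Suppose a segment of a grid line in a rectangle reads $w^{\pm1}$, where $w$ is positive. Sliding the segment across the rectangle traces a reduced path in $\mathcal C(w)$. The grid line followed by the initial point of $w$ reads the same word as that path.

## 3. A graph of words

### A self-similar matrix

Let $\mathbb F=\mathbb Z/3$. Define the Delannoy numbers $D(i,j)\in\mathbb F$ by $D(i,0)=D(0,j)=1$ and
$$D(i+1,j+1)=D(i,j)+D(i+1,j)+D(i,j+1).$$
They are symmetric in $i$ and $j$.

**Lemma 3.1.** *Let $N$ be a power of $3$.*
1. *$D(N,j)=1$ for $0\le j<N$, and $D(N,N)=0$.*
2. *If $0<j\le N$, then $D(i,j)\neq1$ for some $i\le N$.*
3. *For $0\le i,i'<N$, the sum $\sum_{j<N}(-1)^{i+j}D(i,j)D(i',j)$ is $1$ if $i=i'$ and $0$ otherwise.*

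*Proof.* The generating function of $D$ is $1/p$, where $p(s,t)=1-s-t-st$. In characteristic $3$ it equals $p(s,t)^2/p(s^3,t^3)$, and $p^2$ has degree $2$ in each variable. This gives the classical Lucas property: $D(i,j)=\prod_kD(i_k,j_k)$, where $i_k,j_k$ are the ternary digits of $i,j$. The values on digits are
$$\begin{pmatrix}1&1&1\\1&0&-1\\1&-1&1\end{pmatrix}.$$
Part 1 follows. For part 2, take $i=3^k$ with $j_k\ne0$. Part 3 is a direct check for $N=3$. For general $N$ the sum factors over digits, because $(-1)^j=\prod_k(-1)^{j_k}$. ∎

### Encoding the machine

Fix a tripling machine. Regard $A$ as a subset of a finite $\mathbb F$-vector space $V_0$. Put $V=V_0\oplus\mathbb F$ and $\Sigma=V\times\{0,1\}$. The three coordinates of an element of $\Sigma$ are its *symbol*, *head* and *flag*.

A *string* is a word
$$(x_0,1)\cdots(x_{N-2},1)(x_{N-1},0)$$
over $\Sigma$, where $N$ is a power of $3$. We identify it with $x\in V^N$. A tape is encoded by the string with the same symbols, with head coordinate $1$ at the scanned cell and $0$ elsewhere.

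We use two operations on strings.

- The map $\mathbf D$ is given by $(\mathbf Dx)_j=\sum_iD(i,j)x_i$. It is bijective by Lemma 3.1(3).
- The map $S$ moves every head coordinate one place to the right, inserts $0$ at the left, and fixes the symbols. It is defined when the last head coordinate is $0$, and it is injective.

For each state $q$, take horizontal letters $\langle_q$, $\rangle_q$, and $a_q$ for $a\in\Sigma$. For each instruction $\iota$, take vertical letters $\langle_\iota$, $\rangle_\iota$, and $a_\iota$ for $a\in\Sigma$. These are the *public* letters. For a string $x$, let $\langle x\rangle_q$ be $x$ enclosed in brackets, with the subscript $q$ on every letter. Define $\langle x\rangle_\iota$ in the same way.

An instruction $\iota$ from $q$ to $q'$ has two *frames*, $(q,\iota)$ and $(q',\iota)$. Each frame carries a number $\sigma\in\{0,1\}$ and a substitution $\theta:U\to\Sigma^\mu$, where $U\subseteq\Sigma$ and $\mu\in\{1,3\}$. By default $\sigma=0$, $\mu=1$ and $\theta=\mathrm{id}_\Sigma$. The exceptions are listed below. In the last two lines, $U$ is the set of letters on which $\theta$ is specified.

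| Instruction | Frame | Data |
|---|---|---|
| move right | $(q,\iota)$ | $\sigma=1$ |
| move left | $(q',\iota)$ | $\sigma=1$ |
| write $a\to a'$ | $(q',\iota)$ | $\theta(a,1,\eta)=(a',1,\eta)$, and $\theta(b,0,\eta)=(b,0,\eta)$ for $b\in A$ |
| triple | $(q',\iota)$ | $\theta(\#,1,0)=(\#,0,1)(\#,0,1)(\#,1,0)$, and $\theta(b,0,1)=(b,0,1)^3$ for $b\in A\setminus\{\#\}$ |

In every frame, each of the $\mu$ coordinates of $\theta$ is injective. Also, a word $x$ over $U$ is a string if and only if $\theta(x)$ is a string.

For each frame $(q,\iota)$ and each string $x$ over $U$ in the domain of $S^\sigma$, join
$$\langle\theta(x)\rangle_q\quad\text{to}\quad\langle\mathbf DS^\sigma x\rangle_\iota$$
by an edge. Let $w_0=\langle x\rangle_q$ encode the initial configuration, and let $\Gamma$ be the component of $w_0$ in the resulting graph.

**Lemma 3.2.** *Some vertex of $\Gamma$ within distance $2n$ of $w_0$ has length at least $\ell(n)$. Every vertex within distance $n$ of $w_0$ has length at most $\ell(n)+2$.*

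*Proof.* A word $\langle y\rangle_\iota$ has at most one neighbour for each of the two frames of $\iota$, and it is no longer than any neighbour. Suppose it has two neighbours and one encodes a configuration. By the table, so does the other, and the two are related by $\iota$. Every step of the machine arises in this way. This proves the first assertion.

Let $c_k$ be the configuration at time $k$. We claim that every configuration within distance $2k$ of $w_0$ leads to $c_k$ in zero or more steps. Indeed, suppose $c$ leads to $c_k$. Then every predecessor of $c$ leads to $c_{k+1}$. By determinism, so does the successor of $c$. This proves the claim by induction. No step shortens the tape, so the second assertion follows. ∎

## 4. Tiles that realize $\Gamma$

We build tiles for each frame $(q,\iota)$. All letters other than the public ones are private to their frame.

### The core

A *node* is a pair $P=(\delta,\epsilon)\in\mathbb F\times\{\pm1\}$. We call $\delta$ its *value*. A *core letter* is a tuple $(P,P',a,c)$. Its *start* $P$ and *end* $P'$ are nodes of opposite signs, its *cargo* is $a\in\Sigma$, and its *register* is $c\in V$. We take one horizontal and one vertical letter for each such tuple.

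To specify a *core tile*, choose cargos $a=(u,\eta)$ and $b=(v,\zeta)$, registers $c,e\in V$, and nodes
$$P_{00}=(\delta_{00},\epsilon),\quad P_{10}=(\delta_{10},-\epsilon),\quad P_{01}=(\delta_{01},-\epsilon),\quad P_{11}=(\delta_{11},\epsilon)$$
with $\delta_{11}=\delta_{00}+\delta_{10}+\delta_{01}$. Its sides are
$$\begin{aligned}
\text{bottom}&=(P_{00},P_{10},a,c),&\text{top}&=(P_{01},P_{11},a,\,c+\epsilon\Lambda^-v),\\
\text{left}&=(P_{00},P_{01},b,e),&\text{right}&=(P_{10},P_{11},b,\,e+\Lambda^+u).
\end{aligned}$$
If $\sigma=0$, the maps $\Lambda^\pm:V\to V$ are multiplication by $\delta_{00}$. If $\sigma=1$, they multiply the symbol by $\delta_{00}$ and the head coordinate by $\pm\delta_{10}$.

Two adjacent sides give three nodes, and hence the fourth. They also give both cargos, and hence the remaining registers. So the core tiles are deterministic.

A core letter with cargo $(u,\eta)$ is called

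- *initial* if its start and end both have value $1$ and its register is $0$;
- *final* if its start has value $1$, its end has value $\eta$, and its register is $u$.

In both cases we require the cargo of a horizontal letter to lie in $U$. An initial or final letter with cargo $a$ has a *name*. The name is $a_\iota$ if the letter is vertical, and $\theta(a)_q$ if it is horizontal.

If $\mu=3$, we now cut each core tile vertically into three tiles. Each horizontal core letter is replaced by three new letters, joined at two new nodes that belong only to that letter. The two cuts receive new vertical letters that belong only to that tile. This preserves determinism. The three parts of an initial or final letter are again called initial or final, and their names are the three letters of $\theta(a)_q$.

Since each coordinate of $\theta$ is injective, we have:

> **(∗)** An initial letter is determined by its name and its start, and also by its name and its end. The same holds for final letters.

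### The walls

For each node $P$, take vertical letters $\mathsf B_P,\mathsf T_P$ and horizontal letters $\mathsf L_P,\mathsf R_P$. Put $P_0=(1,+1)$, $P_1=(1,-1)$ and $P_2=(0,+1)$. Add the following tiles, where $f$ has start $P$, end $P'$ and name $\bar f$.

| Tile | bottom | top | left | right |
|---|---|---|---|---|
| bottom wall ($f$ horizontal, initial) | $\bar f$ | $f$ | $\mathsf B_P$ | $\mathsf B_{P'}$ |
| top wall ($f$ horizontal, final) | $f$ | $\bar f$ | $\mathsf T_P$ | $\mathsf T_{P'}$ |
| left wall ($f$ vertical, initial) | $\mathsf L_P$ | $\mathsf L_{P'}$ | $\bar f$ | $f$ |
| right wall ($f$ vertical, final) | $\mathsf R_P$ | $\mathsf R_{P'}$ | $f$ | $\bar f$ |
| SW | $\langle_q$ | $\mathsf L_{P_0}$ | $\langle_\iota$ | $\mathsf B_{P_0}$ |
| SE | $\rangle_q$ | $\mathsf R_{P_1}$ | $\mathsf B_{P_1}$ | $\langle_\iota$ |
| NW | $\mathsf L_{P_1}$ | $\langle_q$ | $\rangle_\iota$ | $\mathsf T_{P_1}$ |
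| NE | $\mathsf R_{P_2}$ | $\rangle_q$ | $\mathsf T_{P_2}$ | $\rangle_\iota$ |

The tiles of all frames together are the *machine tiles*. Brackets and the letters $\mathsf B,\mathsf T,\mathsf L,\mathsf R$ are *outer* letters. All other letters introduced so far are *middle* letters.

**Lemma 4.1.** *The machine tiles are deterministic.*

*Proof.* The nine kinds of tile form a $3\times3$ array with the core in the centre. A horizontal letter determines the column of this array, and a vertical letter determines the row. So two adjacent letters determine the kind of tile.

They also determine the frame: either one of them is private, or their subscripts are $q$ and $\iota$. Within a frame, the tiles SW, SE, NW and NE are unique, the wall tiles are determined by (∗), and the core is deterministic. ∎

**Proposition 4.2.** *Let $w$ be a vertex of $\Gamma$. For the machine tiles, the following hold.*
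1. *$\mathcal C(w)$ is a wedge at $w$ of directed loops and dead-end arcs, each of length at most $3|w|$.*
2. *The loops read exactly the neighbours of $w$ in $\Gamma$. For each neighbour $v$, some tiled rectangle has two opposite sides reading $w$ and the other two reading $v$.*
3. *Every word in $\mathcal C(w)$ has both outer and middle letters. Only $w$ contains a public letter.*

*Proof.* First let $w$ be horizontal. Fix a frame and a string $x$ over $U$, of length $N$. For $0\le j\le N$, an *inner word of height $j$* is a word $\mathsf L_Pf_0\cdots f_{N-1}\mathsf R_{P'}$ with these properties:

- The $f_i$ are horizontal core letters whose cargos spell $x$. Each is cut in three if $\mu=3$.
- They form a path from $P$ to $P'$ through the nodes $\bigl(D(i,j),(-1)^{i+j}\bigr)$, $0\le i\le N$.

*Rows at $w$.* A row with bottom $w$ begins with the SW tile of some frame, and by determinism that tile determines the row. The row continues with bottom wall tiles and ends with SE. So its top is an inner word of height $0$, for the string $x$ with $w=\langle\theta(x)\rangle_q$. In the same way, a row with top $w$ is a top wall, and its bottom is an inner word of height $N$ by Lemma 3.1(1).

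*Rows above an inner word of height $j$.* The first tile is NW or a left wall tile.

If it is NW, the row is a top wall ending with NE. This forces $D(N,j)=0$, so $j=N$. The row is unique and its top is $\langle\theta(x)\rangle_q$.

Otherwise the row consists of core tiles between a left and a right wall tile. Its leftmost vertical core letter is initial, and its rightmost is final. Finality forces $D(N,j)=1$, so $j<N$. The upper left node has value $1$, and the recurrence then shows that the top word has height $j+1$. The vertical register begins at $0$, and its increments depend only on the nodes and on $x$. So its last value is determined. Finality now determines the cargo of the row, including its flag $D(N,j+1)$. Hence there is at most one such row.

*Rows below an inner word of height $j$.* The first tile is SW or a left wall tile.

If it is SW, the row is a bottom wall and all the node values equal $1$. So $j=0$ by Lemma 3.1(2). The row is unique and its bottom is $\langle\theta(x)\rangle_q$.

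Otherwise the lower left node has value $1$, and the recurrence determines the other lower nodes. If $j=0$, their values would alternate and end in $(-1)^N=-1$, contradicting finality. So $j\ge1$ and the bottom word has height $j-1$. The row is unique, as before.

Thus each inner word has at most one incoming and one outgoing edge. Along these edges the string $x$ is constant and the height rises by one. This proves parts 1 and 3 for horizontal $w$, with arcs of length at most $N+2$.

For vertical $w$, exchange rows and columns in this argument. If $\mu=3$, apply it to the uncut core tiles. A column of thirds of tiles determines the uncut column, and a word along a cut has exactly one column on each side. The arcs now have length at most $3N+2\le 3|w|$.

*The loops.* A loop is a tiled rectangle consisting of an $N\times N$ core, before cutting, surrounded by walls. The cargos of its columns form a string $x$ over $U$, and those of its rows form a string $y$. Its bottom and top read $\langle\theta(x)\rangle_q$. Its left and right sides read $\langle y\rangle_\iota$.

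Given $x$ and $y$, this rectangle exists exactly when all registers end with the values required by finality:
$$y_j=\sum_{i<N}\Lambda^+_{ij}x_i,\qquad x_i=\sum_{j<N}(-1)^{i+j}\Lambda^-_{ij}y_j.\tag{1}$$
Here $\Lambda^\pm_{ij}$ belongs to the core tile in position $(i,j)$.

On the symbol coordinates, and on all coordinates if $\sigma=0$, the first equation says $y=\mathbf Dx$. The second then follows from Lemma 3.1(3).

It remains to treat the head coordinate when $\sigma=1$. Since $D(N,j)=D(0,j)$ for $j<N$, the first equation says $y=\mathbf Dx'$, where $x'=(x_{N-1},x_0,\dots,x_{N-2})$. The second says
$$x_i=\sum_{j<N}(-1)^{i+1+j}D(i+1,j)\,y_j.$$
For $i<N-1$ this holds by Lemma 3.1(3). For $i=N-1$ it becomes $x_{N-1}=-x_{N-1}$, that is, $x_{N-1}=0$.

So in every case, (1) says exactly that $S^\sigma x$ is defined and $y=\mathbf DS^\sigma x$. This proves part 2. ∎

## 5. The group

Fix $d\ge1$. We give all letters introduced so far *level $0$*, and add two families of tiles. To make a horizontal letter *commute* with a vertical letter means to add the tile with the first on its bottom and top and the second on its left and right.

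**The $z$-letters.** Add vertical letters $z_1,z_2$ and horizontal letters $z_3,z_4$, with these commutations:

- $z_1$ commutes with the horizontal outer letters, and $z_2$ with the horizontal middle letters.
- $z_3$ commutes with the vertical outer letters, and $z_4$ with the vertical middle letters.
- Each of $z_1,z_2$ commutes with each of $z_3,z_4$.

**The tower.** Put $g_{0j}=w_0$ for $1\le j\le d+1$. For $1\le i\le d$ and $1\le j\le d+1-i$, let $p=|g_{i-1,j}|$ and add letters $s_{ij}$ and $t_{ij}(k)$, $k\in\mathbb Z/p$. These letters have *level $i$*. They are vertical for odd $i$ and horizontal for even $i$. Put
$$t_{ij}=t_{ij}(0),\qquad g_{ij}=t_{ij}s_{ij}.$$

Add $p$ tiles forming a *band*, which is a row if $i$ is odd and a column if $i$ is even. The band goes from the word $g_{i-1,j}$ to the word $g_{i-1,j+1}$. Its successive rungs are $t_{ij}(0),\dots,t_{ij}(p-1),t_{ij}(0)$. Thus
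$$g_{i-1,j}\,t_{ij}=t_{ij}\,g_{i-1,j+1}.$$
Finally, make $s_{ij}$ commute with $z_3$ if $i$ is odd, and with $z_1$ if $i$ is even.

The enlarged tile set is deterministic. A corner with a $z$-letter lies in a commutation tile. A corner with letters of levels $i-1$ and $i$ lies in a band tile, which is determined by the rung at that corner. All other corners lie in machine tiles.

From now on, $X$, $G$ and $\mathcal C(w)$ refer to the enlarged tile set. Its construction is effective. Opposite sides of any tile either have the same level or carry the same $z$-letter.

Let $\Gamma^+$ be $\Gamma$ with the one-letter words $t_{1j}$ added as leaves adjacent to $w_0$. The upper bound in Lemma 3.2 still holds in $\Gamma^+$.

**Lemma 5.1.** *There is an integer $C$ with the following properties.*
1. *For each vertex $w$ of $\Gamma^+$, every reduced path of length $C|w|$ in $\mathcal C(w)$ has a subpath reading $v^{\pm1}$, for some neighbour $v$ of $w$ in $\Gamma^+$.*
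2. *Let $Y$ be a side of a hyperplane dual to a $t_{ij}$-edge. Every geodesic of length $C$ in $Y$ has a subpath reading $g_{i-1,j'}^{\pm1}$, for some $j'$.*
3. *A side of a hyperplane dual to an $s_{ij}$-edge carries only $z$-letters and letters of level $i+1$.*

*Proof.* Let $w\in\Gamma$, and let $u$ lie in the component described in Proposition 4.2. Consider a new row or column incident to $u$. Its rungs cannot be $z$-letters, because $u$ has both outer and middle letters. So its rungs have level $1$, and $u$ is a subword of a power of $w_0$. Then $u$ is public, so $u=w$. The brackets force $w=w_0$ and force the row to be a whole band.

Thus the only new edges are loops at $w_0$ labelled $t_{1j}$. Hence $\mathcal C(w)$ is still a wedge of loops and dead ends of length at most $3|w|$. Any reduced path of length $7|w|$ in it runs round a whole loop. This proves part 1 for $w\in\Gamma$.

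The graph $\mathcal C(t_{ij})$ has one cycle of length $p$ for each band of level $i$. These cycles are based at $t_{i1},t_{i2},\dots$. The only other edges join consecutive base points, one edge for each band of level $i+1$. So a reduced path of length $2p+d$ runs round a whole cycle, starting from its base point. This gives part 1 for $w=t_{1j}$.

A geodesic in $Y$ borders a strip of squares in the carrier, and this strip traces a reduced path in $\mathcal C(t_{ij})$. This gives part 2.

For part 3, the letters $s_{ij}$ occur only in commutation tiles and in bands of level $i+1$. In each of these tiles the opposite letter is some $s_{ij'}$. ∎

## 6. The upper bound

**Proposition 6.1.** $\mathrm{Div}_1(r)=O(r^{d+1}\kappa(r))$.

*Proof.* Let $\phi:G\to\mathbb Z$ send every letter to $1$, so that $|g|\ge\phi(g)$. Fix an integer $R\ge1$, and let $\Delta$ be the path metric of the subgraph $\{\phi\ge R\}$. Left multiplication by a positive word does not increase $\Delta$.

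Put $z=z_1$. For a positive word $u$, let $u[R]$ be the prefix of length $R$ of $uuu\cdots$. Define
$$b(u)=\Delta(z^R,u[R]),\qquad c(u)=\Delta(z^R,uz^R).$$
Then
$$c(uv)\le c(u)+c(v),\qquad b(u)\le c(u[R])+R.\tag2$$

Suppose a tiled rectangle has two opposite sides reading $u$ and the other two reading $v$. Repeat it periodically over a quadrant. The two far sides of the $R\times R$ square at the origin join $u[R]$ to $v[R]$ within $\{\phi\ge R\}$. Hence
$$b(u)\le b(v)+2R.\tag3$$

In particular $b(z_k)\le4R$ for each $k$. If all letters of $u$ commute with the same $z_k$, we can pass from $z^R$ to $z_k^R$, then to $z_k^Ru=uz_k^R$, and then to $uz^R$. This gives
$$c(u)\le8R+|u|.\tag4$$

*The word $w_0$.* Let $n=\kappa(R)$. By Lemma 3.2, some $w\in\Gamma$ within distance $2n$ of $w_0$ has $|w|\ge\ell(n)\ge R/n$. Each prefix of $w$ is a product of at most three words to which (4) applies. So $w[R]$ is a product of at most $3n$ such words, and (2) gives $b(w)\le24nR+2R$. Applying (3) along a path in $\Gamma$, as Proposition 4.2(2) allows, we get
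$$b(w_0)\le28nR+2R=O(R\kappa(R)).$$

*The tower.* Repeating a band periodically shows that a single edge joins $g_{i-1,j}[R]$ to $t_{ij}\cdot g_{i-1,j+1}[R]$. Together with (2), this gives
$$c(t_{ij})\le b(g_{i-1,j})+1+b(g_{i-1,j+1}),\qquad b(g_{ij})\le R\,\bigl(c(t_{ij})+c(s_{ij})+1\bigr).$$
By (4), $c(s_{ij})=O(R)$. By induction, $c(t_{ij})=O(R^i\kappa(R))$.

The letters $t_{ij}(k)$ with $k\neq0$ are redundant as generators. Call all other letters *main*. We have shown that $c(a)=O(R^d\kappa(R))$ for every main letter $a$.

*Arbitrary points.* There is an integer $L$ such that each $x$ with $|x|=r$ is a word of length at most $Lr$ in the main letters and their inverses. Take $R=(L+2)r$. For consecutive prefixes $x',x''$ of this word, a translate of a path realizing some $c(a)$ joins $x'z^R$ to $x''z^R$. On this translate $\phi\ge R-Lr\ge r$. Concatenating these paths joins $z^R$ to $xz^R$ within $\{|g|\ge r\}$, with total length $O(r^{d+1}\kappa(r))$.

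It remains to join $x$ to $xz^R$. The line $x\langle z\rangle$ is convex, so the distance from $1$ increases along one of its two rays from $x$. If this is the positive ray, follow it. Otherwise follow the negative ray to $xz^{-R}$, and then read $z_3^Rz^{2R}z_3^{-R}$. The horizontal and vertical exponent sums show that this last path stays at distance at least $R$ from $x$. So it stays at distance at least $r$ from $1$.

Every $x$ with $|x|=r$ is now joined to the same point $z^R$ by a path of the required kind. ∎

## 7. The lower bound

### Short detours give thick chains of rectangles

A *chain of thickness $T$* is a sequence of rectangles $Q_k:[0,T]\times I_k\to\widetilde X$, for $0\le k\le K$. The first coordinate is *radial* and the second is *tangential*. We require the last $T\times T$ square of $Q_{k-1}$ to coincide with the first $T\times T$ square of $Q_k$, with the radial and tangential directions exchanged.

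**Lemma 7.1.** *Let $Y,Y'$ be convex subtrees of $\widetilde X$ containing a vertex $o$, and let $R\ge1$ be an integer. Let $\omega$ be an edge path from $Y$ to $Y'$ that stays at distance at least $4R$ from $o$. Put $n=\lfloor|\omega|/2R\rfloor+1$. Then there is a chain of at most $n$ rectangles, of thickness $T\ge R/n-1$, whose first radial side lies in $Y$ and whose last radial side lies in $Y'$.*

*Proof.* Put $\mathcal B_0=\{o\}$, and let $\mathcal B_s$ be the union of the closed cells meeting $\mathcal B_{s-1}$. Each $\mathcal B_s$ is convex and lies within distance $2s$ of $o$. Let $\partial_s$ be the graph spanned by the vertices of $\mathcal B_s\setminus\mathcal B_{s-1}$. The gate map to $\mathcal B_s$ sends vertices outside $\mathcal B_{s-1}$ into $\partial_s$. It preserves $Y$ and $Y'$, since these are convex and contain $o$.

*Step 1: the structure of $\partial_s$.* Let $\pi$ be the gate map to $\mathcal B_{s-1}$. For $x\in\partial_s$, let $W(x)$ be the set of hyperplanes separating $x$ from $\mathcal B_{s-1}$. The vertices $x$ and $\pi(x)$ span an edge or a square, according as $|W(x)|$ is $1$ or $2$. In the second case we call $x$ a *corner*. No vertex of $Y$ or $Y'$ is a corner, because these trees are convex.

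Consider an edge $xy$ of $\partial_s$, dual to a hyperplane $H$. There are two cases.

- Suppose $H$ meets $\mathcal B_{s-1}$. Then $W(x)=W(y)$, and $H$ crosses every member of this set. No three hyperplanes cross pairwise, so neither $x$ nor $y$ is a corner. The edge and its image under $\pi$ are opposite sides of a square.
- Suppose $H$ misses $\mathcal B_{s-1}$. Then, say, $W(y)=W(x)\cup\{H\}$. So $y$ is a corner, $x$ lies in the square spanned by $y$ and $\pi(y)$, and $\pi$ collapses the edge.

In particular, a corner has exactly two edges in $\partial_s$, and they are dual to crossing hyperplanes.

*Step 2: counting corners.* Project $\omega$ to $\mathcal B_{2R}$ and cancel backtracks, obtaining a reduced path $\omega_{2R}$ in $\partial_{2R}$. For $s=2R,\dots,2$, obtain $\omega_{s-1}$ from $\omega_s$ in the same way. Each $\omega_s$ runs from $Y$ to $Y'$. Let $c_s$ be the number of times it passes through a corner. Then
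$$|\omega_{s-1}|\le|\omega_s|-2c_s.\tag5$$

Delete from $\omega_s$ the two edges at each corner. What remains is $c_s+1$ *runs*, some of which may be single vertices. Along each run, $W(x)$ is one fixed hyperplane. The hyperplanes of two consecutive runs cross in the square at the corner between them.

Each run is parallel to its image under $\pi$, so that image is reduced. The hyperplanes dual to the edges of a run all cross the hyperplane of the run. Hence no two of them cross each other.

It follows that the two edges at a corner of $\omega_{s-1}$ come from different runs of $\omega_s$. The edges surviving in $\omega_{s-1}$ keep their order, so
$$c_{s-1}\le c_s.\tag6$$

Suppose equality holds. If $c_s>0$, then every run contains an edge. A backtrack in $\pi(\omega_s)$ could then occur only between two consecutive runs. Its hyperplane would cross the hyperplanes of both runs, giving three pairwise crossing hyperplanes. So no cancellation occurs, and the corners of $\omega_{s-1}$ are exactly the images of the corners of $\omega_s$. The same conclusion is immediate if $c_s=0$.

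*Step 3: a flat annulus.* By (5) and (6), $|\omega|\ge2Rc_R$, so $c_R<n$. The sequence $c_1\le\dots\le c_R$ therefore takes at most $n$ values. Choose $a$ and $T$ with $T+1\ge R/n$ and
$$c_a=\dots=c_{a+T}=K<n.$$

The corners cut each of $\omega_a,\dots,\omega_{a+T}$ into $K+1$ arcs. Parametrize the $k$th arc of $\omega_a$ by $[0,n_k]$. By Step 2, the $k$th arc of the next path is a parallel copy, extended by one edge at each corner.

So we can parametrize the $k$th arc of $\omega_{a+u}$ as $i\mapsto\beta_k(u,i)$ for $-u\le i\le n_k+u$, with no extension at the two ends of the whole path. Here $\beta_k(u,i)$ is adjacent to $\beta_k(u-1,i)$ whenever both are defined.

For $1\le k\le K$, define $E_k$ on $[0,T]^2$ by
$$E_k(u,v)=\begin{cases}\beta_{k-1}(u,\,n_{k-1}+v)&\text{if }v\le u,\\ \beta_k(v,\,-u)&\text{if }u\le v.\end{cases}$$
The diagonal unit squares map to the squares at the corners. The other unit squares map to the squares between the runs and their images. So $E_k$ is a combinatorial map.

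Let $Q_k$ be the union of $E_k$, the grid $\beta_k([0,T]\times[0,n_k])$ and $E_{k+1}$, omitting $E_0$ and $E_{K+1}$. One full tangential line of $Q_k$ is an arc of $\omega_{a+T}$. One full radial line passes through $\partial_a,\dots,\partial_{a+T}$. Both lines are reduced. A square of $\widetilde X$ is determined by two adjacent edges, so all lines parallel to these are reduced too. Thus the $Q_k$ form the required chain. ∎

### The first level

Take a path reading $g_{ij}=t_{ij}s_{ij}$, and let $o$ be its midpoint. Let $Y$ and $Y'$ be the sides containing $o$ of the hyperplanes dual to its first and second edges. Let $F_i(r)$ be the least length, over all $j$, of an edge path from $Y$ to $Y'$ that stays at distance at least $r$ from $o$.

**Lemma 7.2.** *There is $c>0$ such that $F_1(r)\ge c\,r\kappa(r)$ for large $r$.*

*Proof.* Let $\omega$ be such a path for $i=1$, and apply Lemma 7.1 with $R=\lfloor r/4\rfloor$. We claim that
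$$T<C(\ell(n)+2),$$
where $C$ is the constant of Lemma 5.1.

Suppose not. We show by induction that $Q_k$ contains a radial segment reading $w_k^{\pm1}$, where $w_k$ is within distance $k$ of $w_0$ in $\Gamma^+$. For $k=0$ this is Lemma 5.1(2), applied to the radial side in $Y$.

Assume it holds for some $k<K$. By Lemma 3.2, $|w_k|\le\ell(n)+2$. Slide the segment along $Q_k$. By (R), as it crosses the last $T\times T$ square it traces a reduced path of length $T\ge C|w_k|$ in $\mathcal C(w_k)$. By Lemma 5.1(1), that square contains a tangential segment reading $w_{k+1}^{\pm1}$, for some neighbour $w_{k+1}$ of $w_k$. This segment is radial in $Q_{k+1}$, which completes the induction.

So $Q_K$ has a radial edge of level $0$ or $1$. This edge is parallel to an edge of $Y'$, contradicting Lemma 5.1(3). The claim follows.

Therefore $R\le n(T+1)\le3Cn\ell(n)$, and so $n\ge\kappa(R)/3C$. Since $|\omega|\ge2R(n-1)$ and $\kappa$ is unbounded, the lemma follows. ∎

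### The higher levels

**Lemma 7.3.** *Let $\omega$ be an edge path staying at distance at least $r$ from a vertex $o$. Let $\gamma$ be a horizontal or vertical geodesic containing $M$ edge-disjoint subpaths that read words $g_{ij}^{\pm1}$, for a fixed $i\ge1$, and lie within $r/2$ of $o$. Suppose each hyperplane dual to these subpaths has the initial points of $\gamma$ and $\omega$ on one side, and their terminal points on the other. Then $|\omega|\ge MF_i(r/2)$.*

*Proof.* The $2M$ hyperplanes are pairwise disjoint. So the first crossings of them by $\omega$ occur in the same order as along $\gamma$.

For each of the $M$ subpaths, take the part of $\omega$ between the first crossings of its two hyperplanes. This part joins the two sides containing the midpoint of the subpath, and it stays at distance at least $r/2$ from that midpoint. So its length is at least $F_i(r/2)$. These $M$ parts of $\omega$ do not overlap. ∎

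**Proof of Theorem C.** Let $1\le i<d$, and let $\omega$ be a path from $x\in Y$ to $x'\in Y'$ as in the definition of $F_{i+1}(r)$. Let $\gamma$ be the geodesic in $Y$ from $x$ to $o$. By Lemma 5.1(2), it has at least $\lfloor r/2C\rfloor$ edge-disjoint subpaths reading words $g_{ij}^{\pm1}$ within $r/2$ of $o$. By Lemma 5.1(3), their hyperplanes do not cross $Y'$, so they do not separate $o$ from $x'$. Lemma 7.3 gives
$$F_{i+1}(r)\ge\lfloor r/2C\rfloor\,F_i(r/2).$$
With Lemma 7.2, this yields $F_d(r)\ge c'r^d\kappa(r)$ for some $c'>0$ and all large $r$.

Now let $\gamma$ be a geodesic of length $2r$, centred at $1$, that reads a subword of a power of $g_{d1}$. Apply Lemma 7.3 to any path that joins its endpoints and stays at distance at least $\rho r$ from $1$. We obtain
$$\mathrm{Div}_\rho(r)\ge(\rho r/2-2)\,F_d(\rho r/2).$$
For large $r$ this is at least a positive multiple of $r^{d+1}\kappa(r)$. Since $\mathrm{Div}_\rho\le\mathrm{Div}_1$, Proposition 6.1 gives the matching upper bound. ∎

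## 8. Proofs of Theorems A and B

**Lemma 8.1.** *For every admissible $h$, some tripling machine has $\kappa\asymp h$.*

*Proof.* For large $r$, the function $r/h(r)$ is continuous, increasing and unbounded. For large $k$, define $r_k$ by $r_k/h(r_k)=3^k$, and put $H_k=h(r_k)$. The monotonicity conditions give
$$3\le r_{k+1}/r_k\le3^{1/\varepsilon},\qquad H_{k+1}\ge3^\varepsilon H_k.$$

Let $a(m)=\log_2h(2^m)+O(1)$ be the output of one of the given algorithms. Given $k$, search for the least $m$ with $2^{m-a(m)}\ge3^k$, and put $b_k=a(m)$. Then $m=\log_2r_k+O(1)$, so $2^{b_k}\asymp H_k$. Also $m\le2k/\varepsilon+O(1)$. Choosing $\tau$ small enough, we can therefore compute $b_k$ on a one-tape machine in time $O(3^{\varepsilon k/2})$.

Our machine works in stages. Stage $k$ begins with a tape of length $3^k$ that is blank except for $1^k\#$ at its right end. The stage has three parts:

1. Compute $b_k$, keeping the word $1^k\#$.
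2. Mark off $b_k$ cells, and count on them in binary until overflow.
3. Clean the tape so that only $1^{k+1}\#$ remains. Triple it, and shorten the resulting word $1^{3k+3}\#\#\#$ to $1^{k+1}\#$.

Part 2 takes $\asymp2^{b_k}$ steps, because the average number of carries per increment is bounded. Parts 1 and 3 take $O(3^{\varepsilon k/2})$ steps. The whole stage uses $O(3^{\varepsilon k/2})$ cells. We start at a large enough stage that the head never reaches the left end.

Stage $k$ therefore takes $\asymp H_k$ steps. Since $H_k$ grows geometrically, the stage ends at a time $n_k\asymp H_k$, and $n_k\ell(n_k)\asymp3^kH_k=r_k$. Since $\kappa(n\ell(n))=n$ for all $n\ge1$, we get $\kappa(r_k)\asymp h(r_k)$. The ratios $r_{k+1}/r_k$ are bounded, so $\kappa\asymp h$. ∎

**Proof of Theorem A.** *Part 1.* The case $\alpha=2$ is in [Ma]. A machine that halts has $\kappa(r)\asymp r$, so Theorem C gives all integers $\alpha\ge3$.

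Otherwise write $\alpha=d+1+\gamma$, with $d\ge1$ an integer and $0<\gamma<1$. For a rational $\eta>0$, we can compute $\gamma$ to within $1/\lceil\eta m\rceil$ in time $2^{O(\eta m)}$. This gives $\gamma m$ up to a bounded error. Since $\eta$ can be arbitrarily small, $r^\gamma$ is admissible. Now apply Lemma 8.1 and Theorem C.

*Part 2.* The inequality $\alpha\ge2$ is the known gap quoted in Section 1.

A CAT(0) group is finitely presented and has at most quadratic Dehn function [BH, III.Γ.1]. So its word problem is in $\mathsf{NP}$. The condition $|g|\le n$, for a word $g$ and a unary integer $n$, is then also in $\mathsf{NP}$.

Fix a small rational $\rho$, and write $r$ and $n$ in unary. The inequality $\mathrm{Div}_\rho(r)\le n$ says the following: for all geodesic words $u,v$ of length $r$, there is a word $p$ of length at most $n$ such that $up=v$ and $|up'|\ge\rho r$ for every prefix $p'$ of $p$. This condition lies in the polynomial hierarchy. So it can be decided in polynomial space, and in polynomial time if $\mathsf P=\mathsf{NP}$.

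By trying $n=1,2,\dots$, we compute $\mathrm{Div}_\rho(2^m)$ in space $2^{O(m)}$. If $\mathsf P=\mathsf{NP}$, we compute it in time $2^{O(m)}$. Finally,
$$\tfrac1m\log_2\mathrm{Div}_\rho(2^m)=\alpha+O(1/m).$$
Replacing $m$ by a fixed multiple of $m$ gives the required precision. ∎

**Proof of Theorem B.** *Part 1.* Lemma 8.1 and Theorem C give $r^nh(r)$.

For $r^n\log r$, use the machine that repeatedly triples its tape and erases the two extra symbols $\#$. Its tape length grows exponentially with time, so $\kappa(r)\asymp\log r$.

For $r^{n+1}/\log r$, start with the tape $*\,0\,\#$ and repeat three operations. Count in binary on the block of zeros until overflow resets it. Triple the tape. Replace the two extra symbols $\#$ by zeros. The stage with tape length $3^k$ takes $2^{\Theta(3^k)}$ steps. So $\ell(m)\asymp\log m$ and $\kappa(r)\asymp r/\log r$.

*Part 2.* Let $\log_2h(2^m)$ be piecewise linear in $m$, with slopes $1/3$ and $2/3$ alternating on the intervals $[j!,(j+1)!]$. Then $h$ is admissible. The ratio $\log(r^2h(r))/\log r$ has lower limit $7/3$ and upper limit $8/3$. So $r^2h(r)$ and $r^{5/2}$ are incomparable, and both are divergence functions of square groups.

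*Part 3.* Given a Turing machine, build a tripling machine that simulates it on empty input at the right end of the tape. After each simulated step, it triples the tape and compresses the nonblank part back to its previous form. Apply Theorem C with $d=1$.

If the given machine halts, then $\ell$ is bounded and the divergence is $r^3$. Otherwise $\ell$ is unbounded, so $\kappa(r)=o(r)$ and the divergence is $o(r^3)$. An algorithm deciding cubic divergence would therefore solve the halting problem. ∎
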